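\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts}

\newcommand{\Ff}{{\mathbb F}}
\newcommand{\Zz}{{\mathbb Z}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fP}{{\mathfrak P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Proof}{\noindent{\bf Proof:}\quad}
\newcommand{\Remark}{\noindent{\bf Remark:}\ }
\newcommand{\QED}{\qed\medskip\par}
\numberwithin{equation}{section}

\begin{document}

\title[Gauss Sums and the Smallest Blocking Sets]
{Gauss Sums, Carries, and the Smallest Blocking Sets of $PG(2,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sets of points of the projective plane $PG(2,q)$, $q=p^f$, which
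meet every line but contain no line. The least size of such a blocking set
was previously known when $f=1$ and when $f$ is divisible by $2$ or $3$. We
determine it in all remaining cases: if $f>1$ and the largest proper
subfield of $\Ff_q$ has $r_0$ elements, then the least size is
$q+q/r_0+1$. More precisely, we show that a nontrivial small minimal
blocking set of exponent $e$ has at least $q+q/p^e+1$ points, which is sharp
for every $e$ that can occur. This bound was known for blocking sets of
R\'edei type and for linear blocking sets. The proof regards the lines as
translates of a Singer difference set. Stickelberger's theorem for Gauss
sums shows that a power sum over the blocking set vanishes whenever a certain
$p$-adic addition produces few carries, and a count of carries then bounds
the number of tangents through a point. As applications, we obtain the size
of the smallest nontrivial blocking sets with respect to subspaces of
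$PG(n,q)$, and an extension theorem for partial spreads of $PG(3,q)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $q=p^f$ be a power of a prime $p$, and let $B$ be a set of points of the
Desarguesian projective plane $PG(2,q)$. A line is a {\em tangent\/} to $B$
if it contains exactly one point of $B$. It is a {\em secant}, or a
{\em $j$-secant}, if it contains exactly $j\ge2$ points of $B$. We call $B$
a {\em blocking set\/} if every line contains a point of $B$. A blocking set
is {\em nontrivial\/} if it contains no line, {\em minimal\/} if no proper
subset is a blocking set, and {\em small\/} if it has fewer than $3(q+1)/2$
points. For $q>2$, let $b(q)$ denote the least size of a nontrivial blocking
set in $PG(2,q)$.

The determination of $b(q)$ is a classical problem of finite geometry. Bruen
\cite{bruen} proved that $b(q)\ge q+\sqrt q+1$, with equality when $q$ is a
square. Blokhuis \cite{bl94,bl96} proved that $b(p)=3(p+1)/2$ for odd $p$,
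and that $b(p^3)=p^3+p^2+1$. Together with work of Sz\H onyi \cite{szonyi}
and Sziklai \cite{sziklai}, recalled in Section~2, his method gives $b(q)$
for all odd $f$ divisible by 3. To the best of our knowledge, the problem
has remained open whenever $f>1$ is prime to 6. For $f=5$, for instance,
these results give only
$$p^5+p^4-p^3+p^2+1\le b(p^5)\le p^5+p^4+1.$$

The points of $PG(2,q)$ may be identified with the elements of a cyclic
group in such a way that the lines are the translates of one subset. We can
therefore study intersections with lines by means of characters. For a
complex character $\chi$ of a finite Abelian group $G$ and a subset $D$ of
$G$, put $\chi(D)=\sum_{d\in D}\chi(d)$. The following observation is
standard.

\begin{Lemma}\label{lem:char}
Let $B$ and $D$ be subsets of a finite Abelian group $G$, and suppose that
the numbers $|B\cap gD|$, $g\in G$, are all congruent modulo $r$. Then, for
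every nontrivial character $\chi$ of $G$, the algebraic integer
$\chi(B)\overline{\chi(D)}$ is divisible by $r$.
\end{Lemma}

\Proof Let $t$ be the common residue. Since $\sum_g\chi(g)=0$, we have
$$\chi(B)\overline{\chi(D)}=\sum_{b\in B,\,d\in D}\chi(bd^{-1})
=\sum_{g\in G}\chi(g)\bigl(|B\cap gD|-t\bigr).$$
\QED

Let $\xi_n$ denote a complex primitive $n$th root of unity, and let
$\Tr_{u/v}$ denote the trace from $\Ff_u$ to $\Ff_v$. The {\em Gauss sum\/}
attached to a character $\chi$ of $\Ff_{q^3}^*$ is
$$g(\chi)=\sum_{x\in\Ff_{q^3}^*}\chi(x)\,\xi_p^{\Tr_{q^3/p}(x)}.$$
Evans, Hollmann, Krattenthaler and Xiang \cite{ehkx} computed $p$-ranks of
cyclic difference sets by writing their character values as Gauss or Jacobi
sums. They used Stickelberger's theorem to decide which of these values
vanish modulo a prime over $p$, and were left with a problem about carries
in $p$-adic addition. We apply this idea to an unknown set $B$. Its
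character values are not available explicitly, but Lemma~\ref{lem:char} ties
them to those of a line, which are Gauss sums.

In Section~2, we evaluate the character values of a line and collect the
facts about blocking sets that we need. In Section~3, we use Stickelberger's
theorem to show that many power sums over $B$ vanish if the intersection
numbers of $B$ with the lines are constant modulo a power $r$ of $p$; see
Corollary~\ref{cor:monomial}. In Section~4, we count carries and deduce that
certain power sums along the lines through a point are given by polynomials
of low degree; see Theorem~\ref{thm:poly}. One of these polynomials is
nonzero, and it follows that some point of $B$ lies on at most $q-q/r$
tangents; see Theorem~\ref{thm:tangents}.

The main results are in Section~5. There we prove the sharp lower bound for
blocking sets of a given exponent (Theorem~\ref{thm:bound}), and we show that
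\begin{equation}\label{eq:main}
b(q)=q+q/r_0+1
\end{equation}
for every $q$ that is not prime, where $r_0$ is the order of the largest
proper subfield of $\Ff_q$ (Theorem~\ref{thm:main}). With Blokhuis' theorem
for prime fields, this determines $b(q)$ for all $q$. Finally, in Section~6,
we apply \eqref{eq:main} to blocking sets in higher dimensions and to
partial spreads.

\section{Singer Difference Sets and Small Blocking Sets}

View $\Ff_{q^3}$ as a vector space of dimension 3 over $\Ff_q$. The points
of $PG(2,q)$ are then the elements of the cyclic group
$G=\Ff_{q^3}^*/\Ff_q^*$, and the lines are the translates of the
{\em Singer difference set\/}
$$L_0=\{x\in G\mid \Tr_{q^3/q}(x)=0\}.$$
We identify the characters of $G$ with the characters of $\Ff_{q^3}^*$ that
are trivial on $\Ff_q^*$. The next evaluation goes back to Yamamoto
\cite{yam}; see also \cite[Section~2]{ehkx}.

\begin{Theorem}\label{thm:singer}
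For every nontrivial character $\chi$ of $G$, we have $\chi(L_0)=g(\chi)/q$.
\end{Theorem}

\Proof The sum of $\xi_p^{\Tr_{q^3/p}(x)}$ over a coset of $\Ff_q^*$ equals
$q-1$ if the coset belongs to $L_0$, and $-1$ otherwise. Hence
$g(\chi)=q\chi(L_0)-\chi(G)=q\chi(L_0)$.
\QED

We will use the following theorem of Sz\H onyi \cite{szonyi}.

\begin{Theorem}[Sz\H onyi]\label{thm:szonyi}
Every line of $PG(2,q)$ meets a small minimal blocking set in $1$ modulo $p$
points.
\end{Theorem}

Let $B$ be a nontrivial blocking set which meets every line in 1 modulo $p$
points. The {\em exponent\/} of $B$ is the largest integer $e$ such that
every line meets $B$ in 1 modulo $p^e$ points. A secant contains at least
$p^e+1$ and at most $q$ points of $B$, so $1\le e<f$. Put $r=p^e$.

Suppose in addition that $B$ is small and minimal. Sziklai \cite{sziklai}
proved that $\Ff_r$ is then a subfield of $\Ff_q$. The best general lower
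bound for $|B|$ known to us is that of Blokhuis \cite{bl96} (see also
\cite{sziklai}), which comes from the theory of lacunary polynomials:
\begin{equation}\label{eq:blokhuis}
|B|\ge q+1+r\left\lceil\frac{q/r+1}{r+1}\right\rceil .
\end{equation}
The right-hand side equals $q+q/r+1$ when $f/e$ is 2 or 3, and is smaller
when $f/e\ge4$.

The bound $|B|\ge q+q/r+1$ has been proved for two classes of blocking sets.
If $B$ is of {\em R\'edei type}, that is, if some line contains $|B|-q$ of
its points, the bound is part of the theorem of Blokhuis, Ball, Brouwer,
Storme and Sz\H onyi \cite{bbbss} and Ball \cite{ball} on the directions
determined by a function. If $B$ is {\em $\Ff_r$-linear}, that is, if its
points are those spanned by the nonzero vectors of an $\Ff_r$-subspace of
$\Ff_q^3$, it was proved by De~Beule and Van de Voorde \cite{dbvdv},
confirming a conjecture of Sziklai \cite{sziklai}. Sziklai's linearity
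conjecture asserts that all small minimal blocking sets are linear. We
neither use nor prove that conjecture here.

We also need a lemma of Blokhuis and Brouwer \cite{bb}. It rests on the
theorem of Jamison \cite{jam} and Brouwer and Schrijver \cite{bs} that a set
of points meeting all lines of the affine plane $AG(2,q)$ has at least
$2q-1$ elements. We recall the short deduction.

\begin{Lemma}\label{lem:bb}
Let $B$ be a blocking set in $PG(2,q)$, and let $P\in B$ lie on exactly
$\tau\ge1$ tangents. Then $|B|\ge 2q+1-\tau$.
\end{Lemma}

\Proof Take one of the tangents through $P$ as the line at infinity. Delete
$P$ from $B$, and add one affine point on each of the other $\tau-1$ tangents
through $P$. The resulting set meets every affine line. Therefore
$|B|+\tau-2\ge2q-1$.
\QED

The upper bound in \eqref{eq:main} comes from a well-known example.

\begin{Example}\label{ex:trace}
Let $\Ff_r$ be a proper subfield of $\Ff_q$, $r=p^e$, and write
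$T=\Tr_{q/r}$. Put
$$B_r=\{(x,T(x),1)\mid x\in\Ff_q\}\cup\{(x,T(x),0)\mid x\in\Ff_q^*\}.$$
The slopes $T(x)/x$ are $0$ and the $q/r$ elements $1/x$ with $T(x)=1$.
Hence $|B_r|=q+q/r+1<3(q+1)/2$.

Consider the $\Ff_r$-linear map $x\mapsto T(x)-\lambda x$. If $\lambda$ is
not one of the above slopes, this map is bijective, and every affine line of
slope $\lambda$ is a tangent. So is every vertical line. If $\lambda$ is one
of the slopes, an affine line of slope $\lambda$ meets $B_r$ in its point at
infinity and in a coset of the kernel or in nothing else; both cases occur.
The kernel is a nonzero proper $\Ff_r$-subspace of $\Ff_q$, and has $r$
elements if $\lambda\ne0$. The line at infinity contains $q/r+1$ points of
$B_r$. Thus $B_r$ is a nontrivial small minimal blocking set of exponent $e$.
\end{Example}

\section{Stickelberger's Theorem and the Power Sums of a Point Set}

For an integer $n\ge0$, let $s(n)$ be the sum of the digits of $n$ in base
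$p$. Choose a prime ideal $\fp$ of $\Zz[\xi_{q^3-1}]$ over $p$, and identify
its residue field with $\Ff_{q^3}$. Let $\omega$ be the corresponding
Teichm\"uller character of $\Ff_{q^3}^*$, so that $\omega(x)$ reduces to $x$
modulo $\fp$. Let $\fP$ be the prime ideal of $\Zz[\xi_{q^3-1},\xi_p]$ over
$\fp$, and let $v$ be the $\fP$-adic valuation. Then $v(p)=p-1$.
Stickelberger's theorem \cite[Section~11.2]{bew} reads as follows.

\begin{Theorem}[Stickelberger]\label{thm:stick}
If $0<n<q^3-1$, then $v\bigl(g(\omega^{-n})\bigr)=s(n)$.
\end{Theorem}

Throughout this section and the next, we fix an integer $e$ with $1\le e<f$,
and we put
$$r=p^e,\qquad Q=q/r.$$
We do not assume that $e$ divides $f$. A set $B$ of points of $PG(2,q)$ will
be called {\em constant modulo $r$} if its intersection numbers with the
lines are all congruent modulo $r$.

\begin{Theorem}\label{thm:powersum}
Let $B\subseteq G$ be constant modulo $r$. Let $n$ be a multiple of $q-1$
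with $0<n<q^3-1$ and $s(n)<(f+e)(p-1)$. Then $\sum_{x\in B}x^n=0$ in
$\Ff_{q^3}$.
\end{Theorem}

\Proof Since $(q-1)\mid n$, the power $x^n$ depends only on the coset
$x\Ff_q^*$, and $\chi=\omega^n$ is a nontrivial character of $G$. By
Theorem~\ref{thm:singer}, $\overline{\chi(L_0)}=g(\omega^{-n})/q$. Hence, by
Theorem~\ref{thm:stick},
$$v\bigl(\overline{\chi(L_0)}\bigr)=s(n)-f(p-1)<e(p-1)=v(r).$$
By Lemma~\ref{lem:char}, $r$ divides $\chi(B)\overline{\chi(L_0)}$. So
$\chi(B)$ lies in $\fP\cap\Zz[\xi_{q^3-1}]=\fp$. The reduction of $\chi(B)$
modulo $\fp$ is $\sum_{x\in B}x^n$.
\QED

We now pass to homogeneous coordinates, with the convention $0^0=1$.

\begin{Corollary}\label{cor:monomial}
Let $B$ be constant modulo $r$. Let $a,b,c$ be nonnegative integers such
that $a+b+c=q-1$ and
\begin{equation}\label{eq:weight}
s(a)+s(b)+s(c)<(f+e)(p-1).
\end{equation}
Then, in any system of homogeneous coordinates,
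$$\sum_{(X,Y,Z)\in B}X^aY^bZ^c=0.$$
\end{Corollary}

\Proof Each of $X,Y,Z$ is an $\Ff_q$-linear function of $x\in\Ff_{q^3}$, and
so is an $\Ff_{q^3}$-linear combination of $x,x^q,x^{q^2}$. Hence $X^{p^j}$
is a combination of $x^{p^j},x^{p^jq},x^{p^jq^2}$, and likewise for $Y$ and
$Z$.

Put $w=s(a)+s(b)+s(c)$. According to the digits of $a,b,c$, the monomial
$X^aY^bZ^c$ is a product of $w$ factors of the form $X^{p^j}$, $Y^{p^j}$ or
$Z^{p^j}$. It is therefore a linear combination of powers $x^n$ in which $n$
is a sum of $w$ powers of $p$, and $n\equiv a+b+c\equiv0\pmod{q-1}$.

In such a sum we may replace $p^{j+3f}$ by $p^j$, and $p$ copies of $p^j$ by
one copy of $p^{j+1}$. These steps do not change $n$ modulo $q^3-1$ and do
not increase the number of terms. So we may assume that $0<n\le q^3-1$ and
$s(n)\le w$. As $s(q^3-1)=3f(p-1)$, the value $n=q^3-1$ is excluded by
\eqref{eq:weight}. Now Theorem~\ref{thm:powersum} applies to each $x^n$.
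\QED

\Remark Corollary~\ref{cor:monomial} can also be extracted from the work of
Chandler, Sin and Xiang \cite{csx}, who used Jacobi sums and Stickelberger's
theorem to find the invariant factors of the incidence matrices of points
and subspaces of $PG(n,q)$.

\section{Enumeration of Carries and Tangents}

Condition \eqref{eq:weight} says that the addition of $a$, $b$ and $c$ in
base $p$ produces fewer than $e$ carries. This holds automatically when $b$
is a multiple of $Q$.

\begin{Lemma}\label{lem:carry}
Let $a,b,c$ be nonnegative integers with $a+b+c=q-1$. If $Q\mid b$, then
$s(a)+s(b)+s(c)\le(f+e-1)(p-1)$.
\end{Lemma}

\Proof Let $a_i,b_i,c_i$ be the digits of $a,b,c$ in the $i$th place, and let
$\gamma_i$ be the carry from the $i$th place to the next. Then
$\gamma_{-1}=\gamma_{f-1}=0$, and
\begin{equation}\label{eq:add}
a_i+b_i+c_i+\gamma_{i-1}=p-1+p\gamma_i,\qquad i=0,1,\dots,f-1.
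\end{equation}
If $\gamma_{i-1}\le1$, the left-hand side of \eqref{eq:add} is at most
$3p-2$, and so $\gamma_i\le1$. Thus all carries are 0 or 1.

For $i<f-e$ we have $b_i=0$. If moreover $\gamma_{i-1}=0$, the left-hand side
is at most $2p-2$, and so $\gamma_i=0$. Hence $\gamma_i$ can be nonzero only
for the $e-1$ indices with $f-e\le i\le f-2$. Summing \eqref{eq:add} over
$i$, we obtain
$$s(a)+s(b)+s(c)=(p-1)\Bigl(f+\sum_i\gamma_i\Bigr)\le(f+e-1)(p-1).$$
\QED

Fix homogeneous coordinates. The lines through $(0,1,0)$ are $Z=0$ and the
lines $X=\lambda Z$, $\lambda\in\Ff_q$. For a point set $B$ and an integer
$m\ge1$, define
$$\mu_m(\lambda)=\sum_{t\,:\,(\lambda,t,1)\in B}t^m,\qquad\lambda\in\Ff_q.$$

\begin{Theorem}\label{thm:poly}
Let $B$ be constant modulo $r$, and let $1\le m\le r-1$. Then there is a
polynomial $H_m$ over $\Ff_q$ of degree at most $mQ$ such that
$$\mu_m(\lambda)^Q=H_m(\lambda)\qquad\text{for all }\lambda\in\Ff_q.$$
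\end{Theorem}

\Proof Put $b=mQ$, so that $b\le q-Q\le q-2$. As $Q$ is a power of $p$, we
have $\mu_m^Q=\mu_b$. Write
$\mu_b(\lambda)=\sum_{j=0}^{q-1}h_j\lambda^j$. For $0\le a\le q-2$,
$$\sum_{\lambda\in\Ff_q}\lambda^a\mu_b(\lambda)=-h_{q-1-a}.$$
Suppose that $0\le a\le q-2-b$, and put $c=q-1-a-b$. Then $c\ge1$, so the
monomial $X^aY^bZ^c$ vanishes on the line $Z=0$. Hence
$$-h_{q-1-a}=\sum_{(\lambda,t,1)\in B}\lambda^at^b
=\sum_{(X,Y,Z)\in B}X^aY^bZ^c.$$
The last sum is zero by Lemma~\ref{lem:carry} and
Corollary~\ref{cor:monomial}. Thus $h_j=0$ for all $j>b$.
\QED

\Remark For $m=1$, a polynomial of this kind appears in the work of Ball,
Blokhuis, G\'acs, Sziklai and Weiner \cite{bbgsw} on sets meeting all lines
in 0 modulo $r$ points, where it is derived from the R\'edei polynomial. For
blocking sets the decisive case is $m=r-1$. In a related direction, Ward's
divisibility conjecture for Griesmer codes was recently proved by Deng and
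W.~Zhang \cite{dz}, and by G.~Zhang \cite{gz} by means of a hyperplane bound.
We do not use these results.

\begin{Example}
Let $q=r^2$, and let $B$ be the subplane $PG(2,r)$. Then
$\mu_{r-1}(\lambda)$ is $-1$ for $\lambda\in\Ff_r$ and $0$ otherwise. So
$H_{r-1}(\lambda)=-1-(\lambda^r-\lambda)^{r-1}$. This polynomial has degree
exactly $(r-1)Q$, and its zeros correspond to the tangents through $(0,1,0)$.
\end{Example}

To make use of Theorem~\ref{thm:poly}, we have to know that some $H_m$ is not
zero. Let $S$ be a set of $\beta>1$ points on a line $L$, with
$\beta\equiv1\pmod p$, and let $P\in S$. Choose an affine coordinate $y$ on
$L\setminus\{P\}$, and put
$$\pi_m=\sum_{P'\in S\setminus\{P\}}y(P')^m,\qquad m\ge0.$$
Then $\pi_0=\beta-1=0$ in $\Ff_q$. The sums $\pi_0,\dots,\pi_{\beta-2}$
cannot all vanish, since a Vandermonde matrix is nonsingular. We define the
{\em index\/} $\ind(P,S)$ to be the least $m$ with $\pi_m\ne0$. Thus
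\begin{equation}\label{eq:index}
1\le\ind(P,S)\le\beta-2.
\end{equation}
Replacing $y$ by $\alpha y+\gamma$, $\alpha\neq0$, replaces $\pi_m$ by
$\alpha^m\pi_m$ plus a combination of $\pi_0,\dots,\pi_{m-1}$. So the index
does not depend on the choice of $y$.

\begin{Proposition}\label{prop:tangents}
Let $B$ be a nontrivial blocking set of exponent $e$. Let $L$ be a secant,
let $P\in B\cap L$, and put $m=\ind(P,B\cap L)$. If $m\le r-1$, then $P$ lies
on at most $mQ$ tangents.
\end{Proposition}

\Proof A blocking set contained in a line is the whole line, so $B$ is not
contained in $L$. Hence there is a secant through $P$ other than $L$. Choose
coordinates in which $P=(0,1,0)$ and this second secant is $Z=0$. Then $L$
has an equation $X=\lambda_0Z$, and $\mu_m(\lambda_0)\ne0$ by the definition
of the index. So $H_m$ is a nonzero polynomial of degree at most $mQ$.

Each tangent through $P$ has an equation $X=\lambda Z$, and for this
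$\lambda$ the sum $\mu_m(\lambda)$ is empty. Thus distinct tangents through
$P$ give distinct zeros of $H_m$.
\QED

By \eqref{eq:index}, Proposition~\ref{prop:tangents} applies to every point
of an $(r+1)$-secant. We do not yet know that such a secant exists, and the
next lemma takes its place.

\begin{Lemma}\label{lem:index}
Let $S$ be a proper subset of a line $L$ of $PG(2,q)$, with $|S|=\beta$.
Suppose that $\beta\equiv1\pmod r$ and $\beta\not\equiv1\pmod{pr}$. Then
$\ind(P,S)\le r-1$ for some $P\in S$.
\end{Lemma}

\Proof Note that $\beta>1$. Choose a coordinate on $L$ whose point at
infinity is not in $S$, so that $S\subseteq\Ff_q$. Define
$$F(X)=\prod_{t\in S}(X-t),\qquad
\Phi(X)=X-\frac{F(X)}{F'(X)}=\frac{XF'(X)-F(X)}{F'(X)}.$$
Since $\beta\equiv1\pmod p$, the denominator has degree $\beta-1$ and the
numerator has degree at most $\beta-1$. They are coprime because $F$ has no
multiple zero. So $\Phi$ is a rational function of degree $\beta-1$.

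Fix $t\in S$, and put $u=X-t$. The function $1/u$ is an affine coordinate on
$L\setminus\{t\}$, with power sums $\pi_m=\sum_{t'\ne t}(t'-t)^{-m}$.
Expanding in powers of $u$, we find
$$u\,\frac{F'(X)}{F(X)}=1+\sum_{t'\ne t}\frac{u}{u-(t'-t)}
=1-\sum_{m\ge1}\pi_mu^m.$$
Hence, for $m=\ind(t,S)$,
$$\Phi(X)-t=u-\frac{u}{1-\pi_mu^m-\cdots}=-\pi_mu^{m+1}+\cdots.$$
Thus $\Phi(t)=t$, and $\Phi-t$ has a zero of order $\ind(t,S)+1$ at $t$.

Write $\Phi=\Psi^{p^k}$, where $\Psi\in\Ff_q(X)$ has nonzero derivative. The
degree of $\Psi$ is $\delta=(\beta-1)/p^k$. In particular $p^k$ divides
$\beta-1$, and so $p^k\le r$. The order of $\Psi-\Psi(t)$ at $t\in S$ is the
integer
$$n_t=\bigl(\ind(t,S)+1\bigr)/p^k.$$
Let $\Psi=U/V$ in lowest terms. The nonzero polynomial $U'V-UV'$ has degree
at most $2\delta-2$, and it vanishes at $t$ to order at least $n_t-1$.
Therefore
\begin{equation}\label{eq:hurwitz}
\sum_{t\in S}(n_t-1)\le\frac{2(\beta-1)}{p^k}-2.
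\end{equation}

Now assume that $\ind(t,S)\ge r$ for all $t\in S$. If $k=0$, then
$n_t\ge r+1\ge3$, and \eqref{eq:hurwitz} gives $2\beta\le2\beta-4$. If
$k\ge1$, then $n_t\ge(r+1)/p^k>1$, and \eqref{eq:hurwitz} gives
$\beta\le\beta-3$. In both cases we have a contradiction.
\QED

\begin{Theorem}\label{thm:tangents}
Let $B$ be a nontrivial blocking set of exponent $e$. Then some point of $B$
lies on at most $q-q/r$ tangents. Moreover, every point of $B$ on an
$(r+1)$-secant has this property.
\end{Theorem}

\Proof By the maximality of $e$, there is a line $L$ with
$|B\cap L|\not\equiv1\pmod{pr}$. Since $B$ is nontrivial, $B\cap L$ is a
proper subset of $L$. By Lemma~\ref{lem:index}, some $P\in B\cap L$ has index
at most $r-1$. By Proposition~\ref{prop:tangents}, $P$ lies on at most
$(r-1)Q=q-q/r$ tangents. The last assertion follows in the same way from
\eqref{eq:index}.
\QED

\section{The Smallest Nontrivial Blocking Sets}

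We first obtain the lower bound for a given exponent. It requires neither
smallness nor minimality.

\begin{Theorem}\label{thm:bound}
Let $B$ be a nontrivial blocking set in $PG(2,q)$ which meets every line in
$1$ modulo $p$ points, and let $e$ be its exponent. Then
$$|B|\ge q+q/p^e+1.$$
In particular, this holds for every nontrivial small minimal blocking set.
\end{Theorem}

\Proof Put $r=p^e$. By Theorem~\ref{thm:tangents}, some $P\in B$ lies on
$\tau\le q-q/r$ tangents. If $\tau\ge1$, Lemma~\ref{lem:bb} gives
$$|B|\ge2q+1-\tau\ge q+q/r+1.$$
If $\tau=0$, each line through $P$ contains at least $r$ further points of
$B$, so $|B|\ge r(q+1)+1$, which is larger still. The last assertion follows
from Theorem~\ref{thm:szonyi}.
\QED

To determine $b(q)$, we must also know which exponents occur. For small
minimal blocking sets, this is the theorem of Sziklai \cite{sziklai} quoted
in Section~2, which also shows that the $(r+1)$-secants are sublines. The
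results of Section~4 yield a short new proof, which we include.

\begin{Proposition}\label{prop:subfield}
Let $B$ be a nontrivial blocking set of exponent $e\ge1$ with $|B|\le2q$, and
put $r=p^e$. Then $\Ff_r$ is a proper subfield of $\Ff_q$. The set $B$ has an
$(r+1)$-secant, and every $(r+1)$-secant meets $B$ in a subline $PG(1,r)$.
\end{Proposition}

\Proof Write $|B|=q+1+\kappa$. By Theorem~\ref{thm:bound},
$q/r\le\kappa<q$. For a line $L$, put $\beta_L=|B\cap L|$. Counting
incidences and pairs of points, we have $\sum_L\beta_L=(q+1)|B|$ and
$\sum_L\beta_L(\beta_L-1)=|B|(|B|-1)$. Hence
$$\sum_L(\beta_L-1)=q+\kappa(q+1),\qquad
\sum_L(\beta_L-1)^2=q^2+q\kappa+\kappa^2.$$
If there were no $(r+1)$-secant, each $\beta_L-1$ would be 0 or at least
$2r$, and we would have $q^2+q\kappa+\kappa^2>2r\kappa q$. This is
impossible, because $q^2\le r\kappa q$ and
$q\kappa+\kappa^2<2\kappa q\le r\kappa q$.

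Let $L$ be an $(r+1)$-secant, and put $S=B\cap L$. A point $P\in S$ lies on
at most $(|B|-1)/r<2Q$ secants, and hence on more than $q-2Q=(r-2)Q$
tangents. By Proposition~\ref{prop:tangents} and \eqref{eq:index},
\begin{equation}\label{eq:fullindex}
\ind(P,S)=r-1\qquad\text{for all }P\in S.
\end{equation}

Choose a coordinate $Y$ on $L$ such that $0$ and $\infty$ belong to $S$, and
put
$$F(Y)=\prod_{t\in S\setminus\{\infty\}}(Y-t)=\sum_{j=1}^rF_jY^j,
\qquad F_r=1,\quad F_1\ne0.$$
We have $F'/F=\sum_{m\ge0}\pi_mY^{-m-1}$, where the $\pi_m$ are the power
sums at $P=\infty$. By \eqref{eq:fullindex}, $\pi_m=0$ for $m\le r-2$. So
$F'$ is constant, which means that $F_j=0$ unless $j=1$ or $p\mid j$.

Now apply the same argument to $P=0$, with the coordinate $1/Y$. Up to a
scalar, $F$ is replaced by $\sum_jF_jY^{r+1-j}$. We find that $F_j=0$ unless
$j=r$ or $p\mid r+1-j$. Since $p$ cannot divide both $j$ and $r+1-j$, it
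follows that $F(Y)=Y^r+F_1Y$.

This polynomial has $r$ distinct zeros in $\Ff_q$. Dividing them by one
nonzero zero, we see that $\Ff_q$ contains all $r$ zeros of $Y^r-Y$. Thus
$\Ff_r\subseteq\Ff_q$, and $S$ is projectively equivalent to
$\Ff_r\cup\{\infty\}$. The subfield is proper because $e<f$.
\QED

By Proposition~\ref{prop:subfield} and Example~\ref{ex:trace}, the bound of
Theorem~\ref{thm:bound} is attained for every exponent that a nontrivial
small minimal blocking set can have. We can now prove \eqref{eq:main}.

\begin{Theorem}\label{thm:main}
Let $q=p^f$ with $f>1$. Let $\ell$ be the least prime divisor of $f$, so that
$r_0=p^{f/\ell}$ is the order of the largest proper subfield of $\Ff_q$. Then
the smallest nontrivial blocking sets in $PG(2,q)$ have exactly
$$q+q/r_0+1$$
points.
\end{Theorem}

\Proof The set $B_{r_0}$ of Example~\ref{ex:trace} shows that
$b(q)\le q+q/r_0+1<3(q+1)/2$. Let $B$ be a nontrivial blocking set of size
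$b(q)$. Then $B$ is small. It is also minimal, since a subset of $B$ contains
no line. By Theorem~\ref{thm:szonyi}, $B$ has an exponent $e\ge1$. We have
$|B|\le2q$, so Proposition~\ref{prop:subfield} gives $p^e\le r_0$. Hence, by
Theorem~\ref{thm:bound},
$$b(q)\ge q+q/p^e+1\ge q+q/r_0+1.$$
This completes the proof.
\QED

Table~1 compares Theorem~\ref{thm:main} with the bound \eqref{eq:blokhuis}
for a few values of $q$ with $f$ prime to 6.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|}
\hline
$q$ & $2^5$ & $2^7$ & $3^5$ & $3^7$ & $5^5$\\ \hline
bound \eqref{eq:blokhuis} & 45 & 173 & 307 & 2737 & 3651\\ \hline
$b(q)$ & 49 & 193 & 325 & 2917 & 3751\\ \hline
\end{tabular}
\end{center}
\vskip6pt
\caption{}
\end{table}

Theorem~\ref{thm:tangents} also shows that a point on one subline of $B$ lies
on many.

\begin{Corollary}\label{cor:sublines}
Let $B$ be a nontrivial small minimal blocking set of exponent $e$ and size
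$q+1+\kappa$, and put $r=p^e$. If $P\in B$ lies on an $(r+1)$-secant, then
$P$ lies on at least $q/r+1$ secants. At least $(q-\kappa)/r+2$ of them meet
$B$ in a subline $PG(1,r)$.
\end{Corollary}

\Proof Let $\sigma$ be the number of secants through $P$, and $\sigma_1$ the
number of $(r+1)$-secants among them. By Theorem~\ref{thm:tangents},
$\sigma\ge q/r+1$. Counting the other points of $B$ on these lines, we get
$q+\kappa\ge r\sigma_1+2r(\sigma-\sigma_1)$. Hence
$\sigma_1\ge2\sigma-(q+\kappa)/r\ge(q-\kappa)/r+2$. Now apply
Proposition~\ref{prop:subfield}.
\QED

\section{Blocking sets in higher dimensions and partial spreads}

Several results in finite geometry are stated in terms of $b(q)$, and
Theorem~\ref{thm:main} makes them explicit. We give two examples. In this
section $q$ is not prime, and $r_0$ is the order of the largest proper
subfield of $\Ff_q$.

Let $1\le k\le n-1$. A {\em $k$-blocking set\/} in $PG(n,q)$ is a set of
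points meeting every subspace of dimension $n-k$. It is {\em nontrivial\/} if
it contains no subspace of dimension $k$. The following theorem is due to
Beutelspacher \cite{beu} and Heim \cite{heim}.

\begin{Theorem}\label{thm:heim}
For $q>2$, the smallest nontrivial $k$-blocking sets in $PG(n,q)$ are the
cones whose vertex is a subspace of dimension $k-2$ and whose base is a
nontrivial blocking set of size $b(q)$ in a plane skew to the vertex.
\end{Theorem}

\begin{Corollary}\label{cor:higher}
The smallest nontrivial $k$-blocking sets in $PG(n,q)$ have exactly
$$\frac{q^{k+1}-1}{q-1}+\frac{q^k}{r_0}$$
points.
\end{Corollary}

\Proof A cone as in Theorem~\ref{thm:heim} has
$(q^{k-1}-1)/(q-1)+q^{k-1}b(q)$ points. Substitute the value of $b(q)$ from
Theorem~\ref{thm:main}.
\QED

A {\em partial spread\/} of $PG(3,q)$ is a set of pairwise disjoint lines. It
is a {\em spread\/} if it has $q^2+1$ lines, in which case it covers all
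points. The reduction to blocking sets in the next proof is due to Bruen
\cite{bruen71}.

\begin{Corollary}\label{cor:spread}
Every partial spread of $PG(3,q)$ with more than $q^2-q/r_0$ lines is
contained in a spread.
\end{Corollary}

\Proof We may assume that the partial spread $\mathcal S$ is maximal. Write
$|\mathcal S|=q^2+1-\delta$, so that $\delta\le q/r_0$, and suppose that
$\delta>0$. There are $(q+1)(q^2+1)$ planes, and each line lies in $q+1$ of
them. So some plane $\Pi$ contains no line of $\mathcal S$. Each line of
$\mathcal S$ meets $\Pi$ in one point. Hence the set $B$ of uncovered points
of $\Pi$ has $q+\delta$ elements. By the maximality of $\mathcal S$, it
contains no line.

Suppose that a line $L$ of $\Pi$ misses $B$. Then $L$ meets $q+1$ lines of
$\mathcal S$. These are pairwise skew, so they span with $L$ all $q+1$ planes
through $L$. This is impossible, as $\Pi$ is one of these planes. Thus $B$ is
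a nontrivial blocking set of $\Pi$ with at most $q+q/r_0$ points, contrary to
Theorem~\ref{thm:main}.
\QED

\end{document}
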